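\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\reals}{{\bf R}}
\newcommand{\haus}{{\cal H}}
\newcommand{\nodal}{{\cal Z}}
\renewcommand{\div}{\mathop{\rm div}\nolimits}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\providecommand{\qed}{\vrule height 6pt depth 0pt width 3 pt}
\newenvironment{proof}[1][Proof]{\begin{trivlist}\item[\hskip \labelsep
{\it #1. }]}{\hfill \qed \goodbreak \end{trivlist}}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}

\begin{document}

\title{Unique continuation and nodal sets for the mixed problem with an
arbitrary decomposition of the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Omega\subset\reals^n$, $n\geq2$, be a $C^1$ domain, or a Lipschitz
domain with small local constants. We impose the Dirichlet condition on an
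arbitrary closed set $D\subset\partial\Omega$ and the Neumann condition on
the rest of the boundary. We show that a non-zero harmonic function which
satisfies these conditions on an open piece of the boundary cannot have
vanishing Cauchy data on a subset of positive measure. This also holds in
convex domains. When the local constants are small everywhere, we prove the
sharp bound $C\sqrt\lambda$ for the area of the nodal set of an
eigenfunction, and a spectral inequality, with constants independent of $D$.
For the Dirichlet problem, the first two results are theorems of Tolsa and of
Logunov, Malinnikova, Nadirashvili and Nazarov. Our proof uses only the sign of
$u\,\partial u/\partial\nu$ on the boundary.
\end{abstract}

\section{Introduction}

The mixed problem, or Zaremba's problem, prescribes a harmonic function on one
part $D$ of the boundary and its normal derivative on the remaining part $N$.
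Kenig \cite[Problem 3.2.15]{K} asked for a theory of this problem in Lipschitz
domains. Ott and Brown \cite{OB} solved it with data in $L^p$, for $p$ near
$1$, when $D$ and $N$ are separated by a Lipschitz surface, and they asked how
general the decomposition may be. Later work treats rougher interfaces
\cite{TOB}, explicit ranges of $p$ \cite{BC,DL} and variable coefficients
\cite{DU}.

In this theory, one half of the Cauchy data is given at each boundary point,
and the other half is recovered almost everywhere as a non-tangential limit.
This paper concerns that other half. For an open set $U$, we consider
\begin{equation}\label{MP}
\left\{\begin{array}{ll}
\Delta u=0,\qquad&\mbox{in }\Omega\cap U\\
u=0,&\mbox{on }D\cap U\\
\partial u/\partial\nu=0,\qquad&\mbox{on }N\cap U.
\end{array}\right.
\end{equation}
Can a non-zero solution have both $u=0$ and $\nabla u=0$ on a subset of the
boundary of positive measure? How much can it oscillate near the boundary?

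Some boundary condition is needed. Bourgain and Wolff \cite{BW} constructed a
non-zero harmonic function in a half-space of $\reals^n$, $n\geq3$, which is
$C^1$ up to the boundary and vanishes with its gradient on a set of positive
measure. For the Dirichlet condition in a Lipschitz domain, the first question
goes back to Lin \cite{L}. The answer is no in convex domains \cite{AEK} and in
Dini domains \cite{AE,KN}. Tolsa \cite{T} proved the same for $C^1$ domains and
Lipschitz domains with small constant. In that class, Logunov, Malinnikova,
Nadirashvili and Nazarov \cite{LMNN} proved the upper bound in Yau's conjecture
for Dirichlet eigenfunctions, and Gallegos \cite{G} estimated the set of
boundary points near which a solution changes sign.

These results depend on the monotonicity of a frequency function. If the
frequency is centered at an interior point $P$, the Rellich identity produces
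the boundary term $|\partial u/\partial\nu|^2(X-P)\cdot\nu$ on $D$, which is
non-negative in a star-shaped domain. On $N$ the corresponding term has the
opposite sign. In addition, solutions such as $\Re\sqrt z$ produce a term
carried by the interface. The results we know for other boundary conditions
require more smoothness. Unique continuation for the Neumann and Robin problems
is treated in $C^{1,1}$ and Dini domains in \cite{AE,Li}. The sharp nodal bound
for Neumann eigenfunctions is due to Donnelly and Fefferman \cite{DF2} in
analytic domains, and it has been extended to $C^{1,1}$ domains. For mixed
conditions, Cornilleau and Robbiano \cite{CR} proved a Carleman estimate when
the boundary and the interface are smooth.

We extend the theorems of \cite{T} and \cite{LMNN} to the mixed problem, with
no hypothesis on the decomposition. The precise statement is Theorem
\ref{main}. To our knowledge it is new for the pure Neumann problem in $C^1$
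domains when $n\geq3$, and it is new for general $D$ even in a ball. We do not
remove the smallness of the Lipschitz constant. For the Dirichlet problem,
removing it is Lin's conjecture.

The main step is a three-ball inequality at the boundary, whose exponent is
arbitrarily close to Hadamard's. We prove it in section \ref{Three}, using a
Carleman estimate with large parameter $\tau$ in the interior of $\Omega$
only. This leaves an error in a layer of thickness $1/\tau$ along the boundary.
The error is absorbed by a Liouville theorem, proved in section
\ref{Liouville}: a harmonic function in a half-space with
$u\,\partial u/\partial\nu\leq0$ cannot decay exponentially away from the
boundary, even if it may grow exponentially along it. The role of decaying
modes here is suggested by the boundary Carleman estimates of Lebeau and
Robbiano \cite{LR2}. In sections \ref{Index}--\ref{Nodal} we adapt the
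subdivision method of Logunov \cite{Lo1}, in the form developed in
\cite{T,LMNN}, and an iteration of De Silva and Savin \cite{DS}.
Eigenfunctions are treated in section \ref{Eigen}.

\section{Definitions and preliminaries}\label{Definitions}

We write points of $\reals^n$ as $X=(x,t)\in\reals^{n-1}\times\reals$, and
$B_r(X)$ is the open ball, with $B_r=B_r(0)$. Solutions are real valued, and
$u^\pm=\max(\pm u,0)$. A {\em graph domain with constant $\epsilon$} is a set
$\Omega=\{t>\phi(x)\}$, where $\phi$ has Lipschitz constant at most
$\epsilon$. We always take $\epsilon\leq1$. In a graph domain we put
$$
\rho(X)=t-\phi(x),\qquad \hat z=(z,\phi(z)),
$$
$$
\Omega_r(z)=\{X\in\Omega:|x-z|<r,\ \rho(X)<r\}.
$$
The function $\rho$ has Lipschitz constant at most $\sqrt2$.

A boundary point of a Lipschitz domain is {\em $\epsilon$-flat} if, after a
rigid motion, the domain agrees near that point with a graph domain with
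constant $\epsilon$. For any $\epsilon>0$, every boundary point of a $C^1$
domain is $\epsilon$-flat. Almost every boundary point of a convex domain is
$\epsilon$-flat, because the gradient of a convex function is continuous at
each point of differentiability.

Let $D\subset\partial\Omega$ be closed, possibly empty, and let
$N=\partial\Omega\setminus D$. The space $W^{1,2}_D(\Omega)$ is the closure in
$W^{1,2}(\Omega)$ of the functions in $C_0^\infty(\reals^n)$ that vanish near
$D$. We call $u$ a {\em weak solution} of (\ref{MP}) if
$\zeta u\in W^{1,2}_D(\Omega)$ for all $\zeta\in C_0^\infty(U)$, and
$\int_\Omega\nabla u\cdot\nabla\psi=0$ for all $\psi\in W^{1,2}_D(\Omega)$ with
compact support in $U$. A {\em mixed eigenfunction} with eigenvalue $\lambda$
is a non-zero $w\in W^{1,2}_D(\Omega)$ with
$\int\nabla w\cdot\nabla\psi=\lambda\int w\psi$ for all
$\psi\in W^{1,2}_D(\Omega)$. We write $\nodal(u)$ for the set of zeros of $u$
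in $\Omega$, and
$$
M(X,r)=\sup_{\Omega\cap B_r(X)}|u|.
$$

We will use the boundary conditions only through the following property. We say
that $u$ is {\em dissipative in $U$} if it is harmonic in $\Omega\cap U$, lies
in $W^{1,2}(\Omega\cap V)$ for each open $V\Subset U$, and satisfies
\begin{equation}\label{Diss}
\int_\Omega\nabla u^\pm\cdot\nabla\chi\,dX\leq0,\qquad
\chi\in C_0^\infty(U),\quad\chi\geq0.
\end{equation}
Formally, this says that $u\,\partial u/\partial\nu\leq0$.

Weak solutions of (\ref{MP}) are dissipative. Indeed, the test function
$\chi\min(u^+/\delta,1)$ lies in $W^{1,2}_D(\Omega)$ and gives
$$
\int_\Omega\min(u^+/\delta,1)\,\nabla u\cdot\nabla\chi
=-\frac1\delta\int_{\{0<u<\delta\}}\chi|\nabla u|^2\leq0.
$$
We let $\delta\to0$, and then do the same for $-u$. This argument also applies
to the Robin condition $\partial u/\partial\nu+ku=0$ with $k\geq0$.

We record two consequences of (\ref{Diss}). Testing with $\chi u^\pm$ and adding
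gives
\begin{equation}\label{Energy}
\int_\Omega\nabla u\cdot\nabla(\chi u)\,dX\leq0
\end{equation}
for Lipschitz $\chi\geq0$ with compact support in $U$. In particular,
Caccioppoli's inequality holds up to the boundary. Next, if we flatten the
boundary and reflect evenly, then $u^\pm$ become subsolutions of a uniformly
elliptic equation. In a graph domain, Moser's estimate therefore gives
\begin{equation}\label{Moser}
u^\pm(X)\leq C\Big(r^{-n}\int_{\Omega\cap B_r(X)}(u^\pm)^2\Big)^{1/2}
\end{equation}
if $X\in\Omega$ and $\bar\Omega\cap B_r(X)\subset U$. The constant depends only
on $n$.

\begin{lemma}\label{Compact}
Let $\Omega^k=\{t>\phi_k(x)\}$ be graph domains with $\phi_k(0)=0$ and
constants tending to zero. Let $u_k$ be dissipative in $B_{R_k}$, where
$R_k\to R\in(0,\infty]$. Suppose that for each $r<R$ the norms
$\|u_k\|_{L^2(\Omega^k\cap B_r)}$ are bounded for large $k$. Then a subsequence
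of $\tilde u_k(x,t)=u_k(x,t+\phi_k(x))$ converges in $L^2(\reals^n_+\cap B_r)$
for each $r<R$, and locally uniformly in $\reals^n_+\cap B_R$. The limit is
dissipative in $B_R$ for the domain $\reals^n_+$.
\end{lemma}

\begin{proof}
By Caccioppoli's inequality, $\tilde u_k$ is bounded in
$W^{1,2}(\reals^n_+\cap B_r)$. Rellich's theorem and interior estimates give
the convergence to a harmonic function $u$. Then $\tilde u_k^\pm\to u^\pm$
weakly in $W^{1,2}(\reals^n_+\cap B_r)$. In the new variables, (\ref{Diss})
reads $\int A_k\nabla\tilde u_k^\pm\cdot\nabla\chi\leq0$, where the matrices
$A_k$ converge uniformly to the identity. Thus (\ref{Diss}) passes to the
limit.
\end{proof}

We recall three facts about a harmonic function $u$. First, let $V$ be a
connected open set, let $E\subset V$ be compact and let $B\subset V$ be a ball.
The interior three-ball inequality, applied along chains of balls, gives $C$
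and $\theta\in(0,1)$, independent of $u$, with
\begin{equation}\label{Chain}
\sup_E|u|\leq C\big(\sup_B|u|\big)^\theta\big(\sup_V|u|\big)^{1-\theta}.
\end{equation}
Second, there is $\alpha=\alpha(n)\in(0,1)$ with the following property
\cite{L,ARRV}. If $u$ is harmonic near the closure of the half-ball $B_1^+$,
$|u|\leq1$ in $B_1^+$, and $|u|+|\nabla u|\leq\delta$ on the flat part of
$\partial B_1^+$, then
\begin{equation}\label{Cauchy}
\sup_{B_{1/2}^+}|u|\leq C\delta^\alpha.
\end{equation}
Third, if $u\not\equiv0$ is harmonic in $B_{4r}$, then \cite{DF1,L}
\begin{equation}\label{DF}
\haus^{n-1}(\{u=0\}\cap B_r)\leq
Cr^{n-1}\Big(1+\log\frac{\sup_{B_{4r}}|u|}{\sup_{B_r}|u|}\Big).
\end{equation}

Here is our main result.

\begin{theorem}\label{main}
For $n\geq2$ there are $\epsilon_0>0$ and $c_0>0$, depending only on $n$, with
the following properties. Let $\Omega\subset\reals^n$ be a bounded connected
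Lipschitz domain, let $F$ be the set of its $\epsilon_0$-flat boundary points,
and let $D$ be any closed subset of $\partial\Omega$.

a) Let $u\not\equiv0$ be a weak solution of (\ref{MP}), with $\Omega\cap U$
connected. There is a set $\Sigma$ of Hausdorff dimension at most $n-1-c_0$
such that $u$ has a strict sign in $\Omega$ near each point of
$(F\cap U)\setminus\Sigma$, and $u\neq0$ on $(F\cap N\cap U)\setminus\Sigma$.
For almost every $Z\in F\cap U$ we have
\begin{equation}\label{Linear}
\liminf_{X\to Z}\frac{|u(X)|}{|X-Z|}>0
\end{equation}
in each non-tangential approach region. Hence the points of $F\cap U$ at which
$u$ and $\nabla u$ both have non-tangential limit zero form a set of surface
measure zero.

b) If $F=\partial\Omega$, then each mixed eigenfunction $w$ with eigenvalue
$\lambda$ satisfies
$$
\haus^{n-1}(\nodal(w))\leq C\sqrt\lambda.
$$

c) If $F=\partial\Omega$ and $\omega\subset\Omega$ is open and non-empty, then
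each sum $w$ of mixed eigenfunctions with eigenvalues at most $\lambda$
satisfies
$$
\|w\|_{L^2(\Omega)}\leq Ce^{C\sqrt\lambda}\|w\|_{L^2(\omega)}.
$$

The constant in b) depends only on $\Omega$. The constant in c) depends only on
$\Omega$ and $\omega$.
\end{theorem}

The power of $\lambda$ in b) is sharp, since the matching lower bound for large
$\lambda$ holds already in the interior \cite{Lo2}. By the method of Lebeau and
Robbiano \cite{LR1}, part c) gives null controllability of the heat equation
with arbitrary mixed conditions.

\begin{proof}[Outline of the proof]
We attach a doubling index to each boundary cube. By the three-ball inequality
of Theorem \ref{ThreeBall}, the index of a subcube exceeds that of its parent
by at most a factor close to one and an additive constant. If the index is
large, it is halved on at least one subcube, and so it decreases on average.
This is Lemma \ref{Drift}. If the index is bounded, there is a subcube above
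which $u$ has no zeros. This is Lemma \ref{Clear}. The two cases are combined
in Theorem \ref{Local}, which gives part a). Parts b) and c) follow by adding a
variable.
\end{proof}

\section{A Liouville theorem in the half-space}\label{Liouville}

The function $e^{-t}\cos x_1$ is harmonic and decays exponentially away from
the boundary of $\reals^n_+$. We show that a dissipative function cannot behave
in this way, even after it is multiplied by an exponential in the tangential
variables.

\begin{theorem}\label{Liou}
Let $\Omega=\reals^n_+$ and $\xi=(\xi',b)\in\reals^n$, with $b>0$. If $u$ is
dissipative in $\reals^n$ and
$$
\int_{\reals^n_+}e^{2\xi\cdot X}u^2(1+|X|)^{-n-1}\,dX<\infty,
$$
then $u=0$.
\end{theorem}

\begin{proof}
Put $v=e^{\xi'\cdot x}u$. By (\ref{Moser}),
\begin{equation}\label{Growth}
|v(X)|\leq Ce^{-bt}(1+|X|)^{(n+1)/2}.
\end{equation}
The derivatives of $v$ satisfy the same bound for $t\geq t_1$, for any
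$t_1>0$. Let $\hat v(t)$ be the Fourier transform of $v(\cdot,t)$, a tempered
distribution in the variable $\eta$. Since $u$ is harmonic,
$$
\partial_t^2\hat v=\Gamma^2\hat v,\qquad
\Gamma(\eta)^2=|\eta|^2-|\xi'|^2+2i\eta\cdot\xi'.
$$
We choose the root with $\Re\Gamma\geq0$. Then $\Re\Gamma$ is continuous, and
$\Gamma$ is smooth where $\Re\Gamma>0$. By (\ref{Growth}), on each compact set
of frequencies $\hat v(t)$ and $\partial_t\hat v(t)$ are distributions of fixed
order and of size $O(e^{-b't})$ as $t\to\infty$, for every $b'<b$.

We first determine $\hat v$. We have
$$
\hat v(t_1)=\cosh(\Gamma(t-t_1))\,\hat v(t)
-\frac{\sinh(\Gamma(t-t_1))}{\Gamma}\,\partial_t\hat v(t).
$$
The two multipliers are entire functions of $\Gamma^2$. On a compact subset of
$\{\Re\Gamma<b\}$, they and their derivatives in $\eta$ are $O(e^{b''t})$ for
some $b''<b$. Letting $t\to\infty$, we find that $\hat v(t_1)=0$ on
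$\{\Re\Gamma<b\}$. On $\{\Re\Gamma>0\}$, the distribution
$e^{-\Gamma t}(\partial_t\hat v+\Gamma\hat v)$ is independent of $t$ and tends
to zero. Thus $\partial_t\hat v=-\Gamma\hat v$ there.

Let $\kappa$ be a smooth function of $\Re\Gamma$ with $0\leq\kappa\leq1$, which
is zero for $\Re\Gamma\leq b/2$ and one for $\Re\Gamma\geq3b/4$. We have shown
that
$$
v(\cdot,t+s)=k_s*v(\cdot,t),\qquad \hat k_s=\kappa e^{-s\Gamma},
\qquad s,t>0.
$$
The kernel $k_s$ is a Schwartz function, and $|\hat k_s|\leq e^{-sb/2}$.

For $0<\delta\leq1$, let $m(x)=(1+\delta^2|x|^2)^{-n}$ and
$$
H(t)=\int_{\reals^{n-1}}m(x)^2v(x,t)^2\,dx,\qquad S=\sup_{t>0}H(t).
$$
By (\ref{Growth}), $S$ is finite. We have
$|m(x)-m(y)|\leq C\delta|x-y|(1+|x-y|)^{2n}m(y)$. The theorems of Plancherel
and Young then give
$$
\|m(k_s*g)\|_{L^2}\leq(e^{-sb/2}+C_s\delta)\|mg\|_{L^2}.
$$
Given $s>0$, we may therefore choose $\delta$ so that
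$H(t+s)\leq e^{-sb/2}H(t)$ for all $t>0$. It follows that
\begin{equation}\label{Down}
S=\sup_{0<t\leq s}H(t),\qquad H(2s)\leq e^{-sb/2}S.
\end{equation}

Now we use the boundary condition. Let $0<t_1\leq s$. Let $h(t)$ be one on
$[0,t_1]$, zero on $[2s,\infty)$ and linear in between. Put
$W=m^2e^{2\xi'\cdot x}$ and $\chi=\zeta(x)^2W(x)h(t)$, where $\zeta$ is a
cut-off function with $0\leq\zeta\leq1$ and $|\nabla\zeta|\leq1$. By
(\ref{Energy}) and completion of the square,
$$
-\int\zeta^2Wh'u\,\partial_tu\geq
\int\big(\chi|\nabla u|^2+u\,\nabla_x\chi\cdot\nabla_xu\big)
\geq-C_1\int Whu^2\geq-2C_1sS.
$$
Here $C_1$ depends only on $n$ and $|\xi'|$, since
$|\nabla\log W|\leq4n+2|\xi'|$. As $\zeta$ increases to one, the left-hand side
tends to $(H(2s)-H(t_1))/(2(2s-t_1))$. Hence
$H(2s)\geq H(t_1)-8C_1s^2S$. We take the supremum over $t_1$ and use
(\ref{Down}) to obtain
$$
(1-8C_1s^2)S\leq e^{-sb/2}S.
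$$
If $s$ was chosen small enough, this forces $S=0$.
\end{proof}

The form of this theorem that we need says that a weighted solution has little
mass near the boundary.

\begin{lemma}\label{Layer}
Given $b_0,\gamma\in(0,1)$, there are $R>20$ and $\epsilon>0$ with the
following property. Let $\Omega$ be a graph domain with constant $\epsilon$ and
$\phi(0)=0$, and let $u$ be dissipative in $B_R$. If $|\xi|\leq1/b_0$ and
$\xi_n\geq b_0$, then
$$
\int_{\Omega\cap B_{10}}e^{2\xi\cdot X}u^2\,dX\leq
\gamma\int_{\Omega\cap B_R}e^{2\xi\cdot X}u^2(1+|X|)^{-n-1}\,dX.
$$
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $R_k\to\infty$, $\epsilon_k\to0$ and
$\xi_k\to\xi$. We normalize them so that the left-hand side is one. The
integrals on the right are then at most $1/\gamma$, and Lemma \ref{Compact}
applies. The limit is non-zero because of the strong convergence in $L^2$. By
Fatou's lemma it satisfies the hypotheses of Theorem \ref{Liou}. This is a
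contradiction.
\end{proof}

\section{A three-ball inequality at the boundary}\label{Three}

In this section $\Omega$ is a graph domain with $\phi(0)=0$. We fix $0<a\leq1$
and $0<b\leq1/4$, and we set
$$
P=(0,a),\qquad s=|X-P|,\qquad g(s)=-\log s+bs,\qquad\Phi(X)=g(s).
$$
The function $g$ is decreasing on $(0,2]$, and $-g'(s)/s\geq1/8$ there. We
assume that $\epsilon\leq a/16$. Since
$(P-X)\cdot\nabla\rho=a-\rho-\phi+x\cdot\nabla\phi$, we have
\begin{equation}\label{Trans}
\nabla\Phi\cdot\nabla\rho\geq a/16\quad\mbox{and}\quad
\partial_t\Phi\geq a/16\qquad\mbox{if }s<2,\ 0\leq\rho\leq a/4.
\end{equation}

\begin{lemma}\label{Carleman}
Let $0<r_0<2$. There are $C$ and $\tau_0$, depending on $n$, $a$, $b$ and
$r_0$, such that for $\tau\geq\tau_0$ and
$w\in C_0^\infty(\Omega\cap\{r_0<s<2\})$,
$$
\tau\|\rho^{-1}e^{\tau\Phi}w\|_{L^2}\leq C\|e^{\tau\Phi}\Delta w\|_{L^2}.
$$
\end{lemma}

\begin{proof}
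Put $v=e^{\tau\Phi}w$ and $f=e^{\tau\Phi}\Delta w$. If
$\eta\perp\nabla\Phi$ and $|\eta|=|\nabla\Phi|$, then
$$
\Phi''(\nabla\Phi,\nabla\Phi)+\Phi''(\eta,\eta)=(g')^2(g''+g'/s)=(g')^2b/s>0.
$$
Under this condition, H\"ormander's Carleman estimate \cite[Chapter VIII]{H}
holds in the annulus and gives
$\tau^3\|v\|^2+\tau\|\nabla v\|^2\leq C\|f\|^2$ for large $\tau$. Write
$f=Av+Bv$, where $A=\Delta+\tau^2|\nabla\Phi|^2$ and
$B=-2\tau\nabla\Phi\cdot\nabla-\tau\Delta\Phi$. Integration by parts gives
$$
2\int Av\,Bv=\int\Big(4\tau\Phi''(\nabla v,\nabla v)
+4\tau^3\Phi''(\nabla\Phi,\nabla\Phi)v^2-\tau(\Delta^2\Phi)v^2\Big).
$$
The right-hand side is at most $C\|f\|^2$ in absolute value. Hence
$\|Bv\|\leq C\|f\|$, and so
$$
\tau\|\nabla\Phi\cdot\nabla v\|+\tau\|v\|\leq C\|f\|.
$$
Finally, we have the identity
$$
\int(\nabla\Phi\cdot\nabla\rho)\frac{v^2}{\rho^2}
=\int\frac{\div(v^2\nabla\Phi)}{\rho}.
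$$
With (\ref{Trans}) and the Cauchy--Schwarz inequality, this gives Hardy's
inequality $\|v/\rho\|\leq C(\|\nabla\Phi\cdot\nabla v\|+\|v\|)$. The Lemma
follows.
\end{proof}

\begin{theorem}\label{ThreeBall}
Let $0<a\leq1$, $0<r_1<r_2<r_3\leq2$ and
$$
0<\theta<\frac{\log(r_3/r_2)}{\log(r_3/r_1)}.
$$
There are $\epsilon>0$ and $C$, depending only on these numbers and $n$, with
the following property. If $\Omega$ has constant $\epsilon$ and $u$ is
dissipative in a neighborhood of $\bar B_{r_3}(P)$, then
$$
M(P,r_2)\leq C\,M(P,r_1)^\theta M(P,r_3)^{1-\theta}.
$$
\end{theorem}

\begin{proof}
Let $d>0$ be small compared with $r_1$ and $r_3-r_2$, and put
$$
A_1=g(r_1-3d)-g(r_2+2d),\qquad A_3=g(r_2+2d)-g(r_3-3d).
$$
We fix $b$ and $d$ so small that $A_3/(A_1+A_3)\geq\theta$. We divide
$\Omega\cap\{r_1-3d<s<r_3\}$ into the set
$G=\Omega\cap\{r_1\leq s\leq r_3-3d\}$ and its complement $G'$. For large
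$\tau$, we put $v=e^{\tau\Phi}u$ and
$$
I^2=\int_G\frac{v^2}{(1+\tau\rho)^2},\qquad
J^2=\int_{G\cap\{\rho<9/\tau\}}v^2,\qquad
E^2=\int_{G'}v^2.
$$
Our goal is to show that $I\leq CE$.

We begin with the Carleman estimate. Let $\zeta$ be a smooth radial function
which is one for $r_1-d\leq s\leq r_3-2d$ and is supported in
$r_1-2d\leq s\leq r_3-d$. Let $\vartheta$ be a mollification, at scale
$1/\tau$, of the characteristic function of $\{\rho>5/\tau\}$. Then
$\vartheta=0$ for $\rho<3/\tau$, $\vartheta=1$ for $\rho>7/\tau$, and
$|\nabla^j\vartheta|\leq C\tau^j$. For $w=\zeta\vartheta u$ we have
$$
\Delta w=2\nabla(\zeta\vartheta)\cdot\nabla u+u\,\Delta(\zeta\vartheta).
$$
Suppose $Y$ lies in the support of $\nabla(\zeta\vartheta)$. Then
$B_{1/\tau}(Y)$ is contained in $G'\cup(G\cap\{\rho<9/\tau\})$. The weight
$e^{\tau\Phi}$ varies by a bounded factor on this ball. The interior estimate
for $\nabla u$ therefore gives $\|e^{\tau\Phi}\Delta w\|\leq C\tau^2(J+E)$.
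Since $w=u$ on $G\cap\{\rho\geq9/\tau\}$, Lemma \ref{Carleman} implies
\begin{equation}\label{IJ}
I^2\leq C_2(J^2+E^2).
\end{equation}

Next we estimate $J$. Consider the points $\hat z$, with $z$ in the lattice
$(\tau\sqrt n)^{-1}{\bf Z}^{n-1}$, for which $B_{10/\tau}(\hat z)$ meets $G$.
These balls cover $G\cap\{\rho<9/\tau\}$. By (\ref{Trans}), the vectors
$\xi=\nabla\Phi(\hat z)$ satisfy the hypotheses of Lemma \ref{Layer} with a
fixed $b_0$. Let $\gamma\in(0,1)$, and take $R$ and $\epsilon$ from that Lemma.
If $\tau$ is large in terms of $R$, then
$\Omega\cap B_{R/\tau}(\hat z)\subset G\cup G'$, and on this ball
$$
|\tau\Phi(X)-\tau\Phi(\hat z)-\tau\xi\cdot(X-\hat z)|\leq CR^2/\tau\leq1.
$$
We apply Lemma \ref{Layer} to $u(\hat z+\cdot/\tau)$ and find
$$
\int_{\Omega\cap B_{10/\tau}(\hat z)}v^2\leq
e^4\gamma\int_{G\cup G'}v^2(1+\tau|X-\hat z|)^{-n-1}\,dX.
$$
We have $|X-\hat z|\geq\max(|x-z|,\rho(X)/\sqrt2)$, and so
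$$
\sum_z(1+\tau|X-\hat z|)^{-n-1}\leq C(1+\tau\rho(X))^{-2}.
$$
Summing over $z$ gives $J^2\leq C_3\gamma(I^2+E^2)$. The constants $C_2$ and
$C_3$ do not depend on $\gamma$. We fix $\gamma\leq1/(2C_2C_3)$, which also
fixes $\epsilon$. Then (\ref{IJ}) yields $I\leq CE$ for all $\tau$ larger than
some $\tau_1$.

It follows that $\|v\|_{L^2(G)}\leq C\tau E$. Write $M_i=M(P,r_i)$. Since $g$
is decreasing,
$$
E\leq C\big(e^{\tau g(r_1-3d)}M_1+e^{\tau g(r_3-3d)}M_3\big).
$$
By (\ref{Moser}), for $\tau\geq\tau_1$,
\begin{eqnarray*}
M_2&\leq&C\|u\|_{L^2(\Omega\cap B_{r_2+d}(P))}\ \leq\
CM_1+C\tau e^{-\tau g(r_2+d)}E\\
&\leq&C\big(e^{\tau A_1}M_1+e^{-\tau A_3}M_3\big).
\end{eqnarray*}
If $M_1=0$, we let $\tau\to\infty$. Otherwise we choose
$\tau=\tau_1+(A_1+A_3)^{-1}\log(M_3/M_1)$. This gives the Theorem with the
exponent $A_3/(A_1+A_3)$ in place of $\theta$, which suffices because
$M_1\leq M_3$.
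\end{proof}

We will use two special cases, after a translation and a dilation. Suppose that
$u$ is dissipative in a neighborhood of $\bar B_{2r}(\hat z)$. First take
$a=1/8$, the radii $1/32$, $9/8$, $15/8$, and $\theta=1/10$. If $\epsilon$ is
small in terms of $n$, we obtain
\begin{equation}\label{Inward}
M(\hat z,r)\leq C\,M(\hat z+re_n/8,\,r/32)^{1/10}M(\hat z,2r)^{9/10}.
\end{equation}
The ball $B_{r/16}(\hat z+re_n/8)$ is contained in $\Omega$.

For the second case, we define the {\em doubling index}
$$
\beta(z,r)=\log\frac{M(\hat z,2r)}{M(\hat z,r)}.
$$
Take the radii $1/2-a$, $1+a$, $2-a$, with $a$ small. Then $\theta$ may be as
close to $1/2$ as we wish, and
$M(\hat z,r)\leq CM(\hat z,r/2)^\theta M(\hat z,2r)^{1-\theta}$. Thus for each
$\eta>0$ there are $\epsilon>0$ and $C_\eta$ such that
\begin{equation}\label{Mono}
\beta(z,r/2)\leq(1+\eta)\beta(z,r)+C_\eta.
\end{equation}

\section{Decay of the doubling index}\label{Index}

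We continue to work in a graph domain. For a closed cube
$Q\subset\reals^{n-1}$ with sidelength $\ell=\ell(Q)$, we put
$$
T(Q)=\{X\in\Omega:x\in Q,\ \rho(X)<\ell\},\qquad r_Q=4n\ell,\qquad
\beta(Q)=\sup_{z\in Q}\beta(z,r_Q).
$$
Note that $T(Q)\subset B_{r_Q}(\hat z)$ for all $z\in Q$. Whenever we use
$\beta(Q)$, we assume that $u\not\equiv0$ is dissipative in an open set $U$
which contains the balls $\bar B_{2r_Q}(\hat z)$, $z\in Q$, and that
$\Omega\cap U$ is connected. This assumption passes to subcubes, and it implies
that $\beta(Q)$ is finite. For an integer $K$, we let ${\cal D}_K(Q)$ be the
division of $Q$ into $K^{n-1}$ equal cubes.

\begin{lemma}\label{Drift}
There are $K=2^k$, $\mu\in(0,1)$, $C_4\geq1$ and $\epsilon>0$, depending only
on $n$, such that in a graph domain with constant $\epsilon$,
$$
K^{1-n}\sum_{q\in{\cal D}_K(Q)}\beta(q)\leq\mu\beta(Q)+C_4.
$$
\end{lemma}

\begin{proof}
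We will choose $k$ below. Put $p=K^{1-n}$, $\beta=\beta(Q)$ and $r=r_Q$. We
take $\eta$ with $(1+\eta)^k\leq1+p/4$. We take $\epsilon\leq1/(8nK)$ so small
that (\ref{Mono}) holds. Iterating (\ref{Mono}) gives, for $z\in Q$,
\begin{equation}\label{Iter}
\beta(z,2^{-j}r)\leq(1+p/4)\beta(z,2^{-i}r)+C_K,\qquad0\leq i\leq j\leq k.
\end{equation}
In particular, $\beta(q)\leq(1+p/4)\beta+C_K$ for each $q\in{\cal D}_K(Q)$.

We claim that if $\beta$ is large in terms of $K$, then some $q$ has
$\beta(q)\leq\beta/2$. Suppose instead that each $q$ contains a point $z_q$
with $\beta(z_q,r/K)>\beta/2$. For large $\beta$, (\ref{Iter}) gives
$\beta(z_q,2^{-i}r)\geq\beta/4$ for $0\leq i\leq k$. Let $z_0$ be the center of
$Q$ and $M_0=M(\hat z_0,2r)$. Summing over $1\leq i\leq k$, we obtain
$$
M(\hat z_q,r/K)\leq e^{-k\beta/4}M(\hat z_q,r)\leq e^{-k\beta/4}M_0.
$$
Hence $|u|\leq e^{-k\beta/4}M_0$ in the layer
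$\{x\in Q,\ 0<\rho<\ell/K\}$.

Consider the hyperplane $t=\phi(z_0)+\ell/(2K)$. On the part that lies above
$Q$, we have $3\ell/(8K)\leq\rho\leq5\ell/(8K)$. Interior estimates give
$|u|+\ell|\nabla u|\leq CKe^{-k\beta/4}M_0$ on the disk $|x-z_0|<\ell/4$ in
this hyperplane. We apply (\ref{Cauchy}) in the half-ball above this disk, and
we use the bound in the layer below it. This gives
$$
M(\hat z_0,\ell/8)\leq C\big(Ke^{-k\beta/4}\big)^\alpha M_0.
$$
Let $i_0$ be the least integer with $2^{i_0}\geq32n$. If $k\geq i_0$, then
(\ref{Iter}) also gives
$$
\log\frac{M_0}{M(\hat z_0,\ell/8)}\leq\sum_{i=0}^{i_0}\beta(z_0,2^{-i}r)
\leq(i_0+1)(2\beta+C_K).
$$
We fix $k$ so that $\alpha k/4\geq2(i_0+1)+1$. The last two inequalities then
bound $\beta$ in terms of $K$. This proves the claim.

For large $\beta$, the average of the numbers $\beta(q)$ is therefore at most
$$
(1-p)(1+p/4)\beta+p\beta/2+C_K\leq(1-p/4)\beta+C_K.
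$$
For the remaining values of $\beta$, the average is bounded by (\ref{Iter}).
The Lemma follows with $\mu=1-p/4$.
\end{proof}

\section{Solutions with bounded doubling index}\label{Sign}

We say that a cube $Q$ is {\em clear} if $u$ has no zero in $T(Q)$. Every
subcube of a clear cube is clear. To find clear cubes, we use the iteration
from De Silva and Savin's proof of the boundary Harnack principle \cite{DS}. We
observe that it needs only (\ref{Moser}), and so it applies to all dissipative
functions.

\begin{lemma}\label{Positive}
There is $\delta=\delta(n)\in(0,1/8)$ with the following property. Let $u$ be
dissipative in a neighborhood of the closure of $\Omega_{2r}(z)$, and let
$m>0$. If $u\geq-m$ in $\Omega_{2r}(z)$ and $u\geq m$ in
$\Omega_{2r}(z)\cap\{\rho\geq\delta r\}$, then $u>0$ in $\Omega_r(z)$.
\end{lemma}

\begin{proof}
Fix $y$ with $|y-z|<r$. Let ${\cal P}(r,m)$ be the statement that $u\geq-m$ in
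$\Omega_r(y)$ and $u\geq m$ in $\Omega_r(y)\cap\{\rho\geq\delta r\}$. This
holds by hypothesis. We show that ${\cal P}(r,m)$ implies
${\cal P}(r/2,cm)$, with $c=c(n)>0$.

In $\Omega_r(y)$, the function $u^-$ is at most $m$ and vanishes for
$\rho\geq\delta r$. By (\ref{Moser}), $u\geq-\sigma m$ in $\Omega_{3r/4}(y)$,
where $\sigma=C\delta^{1/2}$. Let $X\in\Omega_{r/2}(y)$ with
$\delta r/2\leq\rho(X)<\delta r$. A Harnack chain in $\Omega_{3r/4}(y)$, whose
length does not depend on $\delta$, joins $X$ to $X+\delta re_n$. Harnack's
inequality for $u+\sigma m$ gives $u(X)+\sigma m\geq c_1m$, with
$c_1=c_1(n)\in(0,1)$. We choose $\delta$ so that $\sigma\leq c_1/2$. Then
${\cal P}(r/2,c_1m/2)$ holds.

By induction, $u>0$ at all points above $y$ with $0<\rho<r$.
\end{proof}

\begin{lemma}\label{Clear}
For each $\beta_1$ there are $\epsilon>0$ and an integer $j_1$, depending only
on $n$ and $\beta_1$, with the following property. If $\Omega$ has constant
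$\epsilon$ and $\beta(Q)\leq\beta_1$, then ${\cal D}_{2^j}(Q)$ contains a clear
cube for each $j\geq j_1$.
\end{lemma}

\begin{proof}
We may assume that $Q$ is centered at $0$, that $\phi(0)=0$, and that $r_Q=1$
and $M(0,2)=1$. If the Lemma fails, there are graph domains with constants
tending to zero, and functions $u_k$ with $\beta(Q)\leq\beta_1$, such that no
cube in ${\cal D}_{2^k}(Q)$ is clear for $u_k$. Let $u$ be a limit from Lemma
\ref{Compact}, with $R=2$. Each $u_k$ has $M(0,1)\geq e^{-\beta_1}$. By
(\ref{Moser}) and the convergence in $L^2$, we have $u\not\equiv0$.

We claim that, after a change of sign, there are $m>0$, a point $z$ and a
radius $r$, with $\{|x-z|\leq4r\}\subset Q$, for which
\begin{equation}\label{Start}
u\geq2m\quad\mbox{in }\Omega_{2r}(z)\cap\{t\geq\delta r\},\qquad
C\Big(r^{-n}\int_{\Omega_{4r}(z)}(u^-)^2\Big)^{1/2}\leq m/2.
\end{equation}
Here the cylinders are those of $\reals^n_+$, $\delta$ comes from Lemma
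\ref{Positive}, and $C$ comes from (\ref{Moser}).

Suppose first that the trace of $u$ is not zero almost everywhere on $Q$. Since
$u\in W^{1,2}$, for almost every $z$ the mean of $|u-u(z,0)|^2$ over
$\Omega_{4r}(z)$ tends to zero with $r$. We choose such a point in the interior
of $Q$ with $u(z,0)=3m>0$. Then (\ref{Start}) holds for small $r$, by the mean
value property.

Suppose next that the trace vanishes on $Q$. Then $u$ extends harmonically by
odd reflection. Since $u\not\equiv0$, there is an interior point $z$ of $Q$
with $\partial_tu(z,0)\neq0$. After a change of sign, $u\geq ct$ in
$\Omega_{4r}(z)$ for some $c>0$ and small $r$. Thus (\ref{Start}) holds with
$m=c\delta r/2$.

By (\ref{Start}), the convergence in Lemma \ref{Compact} and (\ref{Moser}), the
functions $u_k$ satisfy the hypotheses of Lemma \ref{Positive} for large $k$.
Hence $u_k>0$ in the cylinder $\Omega_r(z)$ of its own domain. It follows that
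some fixed dyadic subcube of $Q$ is clear for all large $k$. This is a
contradiction.
\end{proof}

\section{Nodal sets and vanishing Cauchy data}\label{Nodal}

\begin{theorem}\label{Local}
There are positive constants $\epsilon_1(n)$, $c_0(n)$ and $C(n)$ with the
following property. Let $\Omega$ be a graph domain with constant $\epsilon_1$,
and let $u$ and $Q$ be as in section \ref{Index}. Then
$$
\haus^{n-1}(\nodal(u)\cap T(Q))\leq C(\beta(Q)+1)\,\ell(Q)^{n-1}.
$$
Moreover, the set of interior points $z$ of $Q$ for which $\hat z$ lies in the
closure of $\nodal(u)$ has upper Minkowski dimension at most $n-1-c_0$.
\end{theorem}

\begin{proof}
Let $K$, $\mu$ and $C_4$ be as in Lemma \ref{Drift}. Put $C_5=C_4/(1-\mu)$ and
$\beta_1=2C_5/(1-\mu)$. Let $L$ be a power of $K$ with
$L\geq\max(K,2^{j_1})$, where $j_1$ comes from Lemma \ref{Clear}. We take
$\epsilon_1$ small enough for these two Lemmas and for (\ref{Inward}). Put
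$p=L^{1-n}$. Iterating Lemma \ref{Drift} gives
$$
p\sum_{q\in{\cal D}_L(Q)}\beta(q)\leq\mu\beta(Q)+C_5.
$$
Let $A=2C_5/p$. We define $W(Q)=0$ if $Q$ is clear, and $W(Q)=\beta(Q)+A$
otherwise. We claim that for some $\Theta=\Theta(n)<1$,
\begin{equation}\label{Contract}
p\sum_{q\in{\cal D}_L(Q)}W(q)\leq\Theta\,W(Q).
\end{equation}
If $Q$ is clear, both sides vanish. Suppose that $Q$ is not clear. If
$\beta(Q)\leq\beta_1$, then one of the cubes $q$ is clear, and the left-hand
side is at most
$$
\mu\beta(Q)+C_5+(1-p)A=\mu\beta(Q)+(1-p/2)A.
$$
If $\beta(Q)>\beta_1$, it is at most
$$
\frac{1+\mu}2\beta(Q)+A\leq
\Big(1-\frac{(1-\mu)\beta_1}{2(\beta_1+A)}\Big)W(Q).
$$
This proves (\ref{Contract}). By iteration,
\begin{equation}\label{Sum}
\sum_{q\in{\cal D}_{L^i}(Q)}W(q)\,\ell(q)^{n-1}\leq
\Theta^iW(Q)\,\ell(Q)^{n-1},\qquad i\geq0.
\end{equation}

Let $T'(Q)=T(Q)\cap\{\rho\geq\ell(Q)/L\}$. We claim that
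\begin{equation}\label{Top}
\haus^{n-1}(\nodal(u)\cap T'(Q))\leq CW(Q)\,\ell(Q)^{n-1}.
\end{equation}
We may assume that $Q$ is not clear. Let $z_0$ be its center. We cover $T'(Q)$
by a bounded number of balls $B$ of radius $\ell(Q)/(8L)$, centered in $T'(Q)$.
Then $4B\subset\Omega\cap B_{2r_Q}(\hat z_0)$. We use (\ref{Inward}) with
$r=r_Q$, and then (\ref{Chain}) along a chain of bounded length. This gives
$$
\sup_B|u|\geq e^{-C(\beta(Q)+1)}M(\hat z_0,2r_Q).
$$
Now (\ref{Top}) follows from (\ref{DF}).

The sets $T'(q)$, with $q\in{\cal D}_{L^i}(Q)$ and $i\geq0$, cover $T(Q)$.
Thus (\ref{Sum}) and (\ref{Top}) give the first assertion.

Finally, by (\ref{Sum}), the number of cubes in ${\cal D}_{L^i}(Q)$ that are
not clear is at most $\Theta^iL^{i(n-1)}W(Q)/A$. For each $i$, these cubes
cover the set in the second assertion. We may therefore take
$c_0=\log(1/\Theta)/\log L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part a)]
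We take $\epsilon_0=\min(\epsilon_1(n),\epsilon_1(n+1))$. The second value will
be needed in the next section. Let $\Sigma$ be the set of points of $F\cap U$
that lie in the closure of $\nodal(u)$. We cover $F\cap U$ by countably many
small coordinate cubes and apply Theorem \ref{Local}. This shows that $\Sigma$
has Hausdorff dimension at most $n-1-c_0$.

Let $\hat z\in(F\cap U)\setminus\Sigma$. For small $r$, the function $u$ has no
zero in the connected set $V=\Omega_r(z)$. We may assume that $u>0$ in $V$. If
$\hat z\in N$, then $u$ solves the Neumann problem near $\hat z$. After we
flatten the boundary and reflect, it is a non-negative solution of a uniformly
elliptic equation in a full neighborhood of $\hat z$. It is therefore
continuous, and $u(\hat z)>0$ by Harnack's inequality.

Let $\cal G$ be the Green function of the Lipschitz domain $V$ with a fixed
pole, and let $\varpi$ be the harmonic measure at that pole. By the maximum
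principle, $u\geq c\,{\cal G}$ outside a small ball about the pole. We use two
results of Dahlberg \cite{D}. First, for $|y-z|<r$ and small $h$,
$$
{\cal G}(\hat y+he_n)\geq c\,h^{2-n}\varpi(B_h(\hat y)).
$$
Second, $\varpi$ and surface measure are mutually absolutely continuous. Hence
$\liminf_{h\to0}u(\hat y+he_n)/h>0$ for almost every such $y$. Harnack's
inequality now gives (\ref{Linear}).

If $u$ and $\nabla u$ both have non-tangential limit zero at $\hat y$, then
$u(\hat y+he_n)=o(h)$. This can happen only on a set of measure zero.
\end{proof}

It follows that one solution determines the decomposition. Suppose that almost
every boundary point is $\epsilon_0$-flat, and that $u\not\equiv0$ solves
(\ref{MP}) for each of two closed sets $D_1$ and $D_2$. Then $u=0$ almost
everywhere on $D_1\cap U$, while $u\neq0$ almost everywhere on
$(\partial\Omega\setminus D_2)\cap U$. By symmetry, $D_1\cap U$ and $D_2\cap U$
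differ by a null set.

\section{Estimates for eigenfunctions}\label{Eigen}

In this section every boundary point of $\Omega$ is $\epsilon_0$-flat. Then so
is every boundary point of $\Omega\times\reals\subset\reals^{n+1}$. We denote
the new variable by $s$. Let $w_j$ be finitely many mixed eigenfunctions, with
eigenvalues $\lambda_j$, and suppose that $f_j''=\lambda_jf_j$. Then
$$
u(X,s)=\sum_jw_j(X)f_j(s)
$$
solves the mixed problem in $\Omega\times\reals$ with Dirichlet set
$D\times\reals$. Hence it is dissipative. For each ball
$B\subset\Omega\times(-1,1)$, we have
\begin{equation}\label{Global}
\sup_{\Omega\times(-1,1)}|u|\leq C\big(\sup_B|u|\big)^\theta
\big(\sup_{\Omega\times(-2,2)}|u|\big)^{1-\theta},
\end{equation}
where $C$ and $\theta\in(0,1)$ depend only on $\Omega$ and $B$. To see this, we
cover $\partial\Omega\times[-1,1]$ by finitely many small balls to which
(\ref{Inward}) applies. This reduces the estimate to a compact subset of
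$\Omega\times(-2,2)$, where we use (\ref{Chain}).

\begin{proof}[Proof of Theorem \ref{main}, part b)]
Let $u=w(X)e^{\sqrt\lambda s}$. By (\ref{Global}), for each fixed ball
$B\subset\Omega\times(-1,1)$,
\begin{equation}\label{Double}
\sup_{\Omega\times(-2,2)}|u|\leq e^{C(1+\sqrt\lambda)}\sup_B|u|.
\end{equation}
We cover the part of $\Omega\times[-1/2,1/2]$ near the lateral boundary by
finitely many small boxes $T(Q)$, each in its own coordinates. Each box
contains a fixed ball. Thus (\ref{Double}) gives
$\beta(Q)\leq C(1+\sqrt\lambda)$, and we may apply Theorem \ref{Local} in
dimension $n+1$. We cover the rest of $\Omega\times[-1/2,1/2]$ by finitely many
interior balls, in which we use (\ref{DF}) and (\ref{Double}). Since
$\nodal(w)$ is an analytic set, we obtain
$$
\haus^{n-1}(\nodal(w))=\haus^n(\nodal(w)\times[-1/2,1/2])
\leq C(1+\sqrt\lambda).
$$
A first eigenfunction has no zeros in $\Omega$. For any other eigenfunction,
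the min-max principle shows that $\lambda$ is at least the first positive
Neumann eigenvalue of $\Omega$. We may therefore replace $1+\sqrt\lambda$ by
$\sqrt\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part c)]
We follow Jerison and Lebeau \cite{JL}. Write $w=\sum w_j$, with the $w_j$
orthogonal. Take $f_j(s)=\sinh(\sqrt{\lambda_j}s)/\sqrt{\lambda_j}$, or
$f_j(s)=s$ if $\lambda_j=0$. Then $u=0$ and $\partial_su=w$ at $s=0$. Put
$S=\sup_{\Omega\times(-2,2)}|u|$. Orthogonality and (\ref{Moser}) give
$$
c\|w\|_{L^2(\Omega)}\leq\sup_{\Omega\times(-1,1)}|u|,\qquad
S\leq Ce^{3\sqrt\lambda}\|w\|_{L^2(\Omega)}.
$$
Let $B_0$ be a small ball in $\reals^n$ with $4B_0\subset\omega$. Interior
estimates for $u$ give $|w|+|\nabla w|\leq CS$ on $2B_0$. Hence
$$
\sup_{B_0}|w|\leq C\|w\|_{L^2(\omega)}^{2/(n+2)}S^{n/(n+2)}.
$$
We apply (\ref{Cauchy}) in the half-ball above $B_0\times\{0\}$. We then apply
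(\ref{Global}) with a ball $B$ inside the concentric half-ball of half the
radius. For some $\gamma\in(0,1)$, this gives
$$
\|w\|_{L^2(\Omega)}\leq C\|w\|_{L^2(\omega)}^\gamma
\big(e^{3\sqrt\lambda}\|w\|_{L^2(\Omega)}\big)^{1-\gamma},
$$
which implies the estimate.
\end{proof}

\section{Further questions}

We close with some problems that our argument leaves open.
\begin{enumerate}
\item Does Theorem \ref{main} hold in every Lipschitz domain? Smallness of the
constant enters first in (\ref{Trans}) and Lemma \ref{Layer}. We do not know
whether Theorem \ref{Liou} has a useful analogue above a steep graph.
\item In a $C^1$ domain, does the set $\Sigma$ have dimension at most $n-2$ for
every $D$?
\item Does the nodal bound for Neumann and mixed eigenfunctions hold in all
convex domains?
\item Are there similar results for the mixed problem for the Lam\'e and Stokes
systems?
\end{enumerate}

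\end{document}
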